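\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\def\CC{\mathbb C}
\def\PP{\mathbb P}
\def\CO{\mathcal O}
\def\CF{\mathcal F}
\def\CW{\mathcal W}
\def\BS{\mathbf S}
\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\dist{\operatorname{dist}}
\let\phi=\varphi
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[Separately meromorphic functions on convex hypersurfaces]
{An extension theorem for separately meromorphic functions on convex
hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G\Subset D\subset\CC^n$, $n\geq2$, be bounded convex domains, with
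$\partial G$ of class $\mathcal C^2$. Call $f\in\mathcal C(\partial D)$
separately meromorphic if it extends meromorphically along every complex line
tangent to $\partial G$ and the extensions are uniformly bounded near
$\partial D$. We prove (Theorem \ref{MER}) that all such functions extend
holomorphically to $D$, except in precisely two situations:

$\bullet$ $D$ is a complex affine image of the ball,

$\bullet$ $\partial D$ and $\partial G$ lie on a common real algebraic
hypersurface of bidegree $(2,2)$.

\noindent If arbitrary singularities in a compact part of $D$ are allowed in
place of poles, then the exceptions are exactly the domains with real analytic
boundary (Theorem \ref{SING}). No regularity of $\partial D$ is assumed. In the
absence of singularities there are no exceptions, as conjectured by Globevnik
and Stout.
\end{abstract}

\maketitle

\section{Introduction. Main results.}

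The following notation is used throughout.

$\bullet$ $G\Subset D\subset\CC^n$, $n\geq2$, are bounded convex domains.
Lines and planes are complex and affine. Let $\Omega$ be the set of lines which
meet $G$. Let $\Sigma$ be the set of {\it tangent lines}, i.e.\ those which
meet $\overline G$ but not $G$. Put $D_\ell:=\ell\cap D$ and
$\Gamma_\ell:=\ell\cap\partial D$.

$\bullet$ A function $f\in\mathcal C(\partial D)$ {\it extends
holomorphically} if it is the restriction of a function from
$\CO(D)\cap\mathcal C(\overline D)$.

$\bullet$ Let $K\subset D$ be compact and convex, possibly empty. An {\it
extension of $f$ along $\ell$ outside $K$} is a function
$f_\ell\in\CO(D_\ell\setminus K)\cap\mathcal C(\overline{D_\ell}\setminus K)$
with $f_\ell=f$ on $\Gamma_\ell$. There is at most one such function.

$\bullet$ A polynomial $\rho(p,\xi)$ on $\CC^k\times\CC^k$ has {\it bidegree}
$(d,d)$ if it has degree $d$ in $p$ and degree $d$ in $\xi$. It is {\it real}
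if $\rho(p,\bar p)$ is real. It {\it vanishes on} $A\subset\CC^k$ if
$\rho(p,\bar p)=0$ for $p\in A$.

$\bullet$ The pair $(G,D)$ is {\it exceptional} if one of the following holds:

(E1) $D$ is the image of the unit ball under a complex affine automorphism;

(E2) a non-zero real polynomial of bidegree at most $(2,2)$ vanishes on
$\partial D\cup\partial G$.

\medskip

The Hartogs theorem and the cross theorems deduce joint holomorphy from
holomorphy along the fibers of a product. Jarnicki and Pflug \cite{JarPfl2003}
showed that on a product cross poles do no harm: separately meromorphic
functions, even with pluripolar singularities, extend to the same envelope as
separately holomorphic ones. One would like to know what remains of this
principle for families of lines with no product structure. The basic example
is the family of tangents to a convex body.\footnote{Cross theorems with
singularities themselves grew out of a problem on the tangents to a circle; see
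\cite{Okt1998}, \cite{Tum2008}.} In the manifold of pairs $(p,\ell)$ with
$p\in\ell$ it gives the twisted cross
$$
\{(p,\ell): p\in\overline D,\ \ell\in\Sigma\}\cup
\{(p,\ell): p\in\partial D,\ \ell\in\Omega\}.
$$
Globevnik and Stout \cite{GloSto1991} conjectured in 1991 that the tangent
lines test holomorphic extendibility. The following cases are in the
literature.

\begin{Theorem}\label{OLD}
Let $f\in\mathcal C(\partial D)$ extend holomorphically to $D_\ell$ for every
$\ell\in\Sigma$. Then $f$ extends holomorphically provided that:

{\rm (a)} $G$ and $D$ are concentric balls \cite{NagRud1976}, or

{\rm (b)} $D$ is a ball and $G$ is smooth and strictly convex
\cite{BarTumZam2007}, or

{\rm (c)} $G$, $D$ are strictly convex and $\partial G$, $\partial D$, $f$ are
real analytic \cite{Agr2007}.
\end{Theorem}

The closest earlier work on meromorphic extensions is due to Dinh
\cite{Din1999b}; see also \cite{Din1999a}. He treats differentiable functions,
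assumes that the curves $\Gamma_\ell$ are far from being real analytic, and
asks about continuous functions. Some assumption on the domains is needed: on
the sphere the function $\bar p_1$ extends along every line with at most one
pole. We determine exactly for which pairs of domains such examples exist.

\begin{Definition}\label{SM}
A function $f\in\mathcal C(\partial D)$ is {\it separately meromorphic} if
there is a compact convex set $K\subset D$ such that

{\rm (*)} $f$ has an extension $f_\ell$ outside $K$ along every
$\ell\in\Sigma$, and the functions $f_\ell$ are bounded by a common constant,

\noindent and if every $f_\ell$ continues meromorphically to $D_\ell$.
\end{Definition}

No relation between the poles on different lines is required. By the maximum
principle, (*) is automatic if the poles stay in a compact subset of $D$ and
their number (with multiplicities) is bounded.

Our principal result is Theorem \ref{MER}. It rests on the next theorem, in
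which the singularities are arbitrary and neither domain has to be smooth.

\begin{Theorem}\label{SING}
Let $f\in\mathcal C(\partial D)$ satisfy {\rm (*)}. Then $f$ extends
holomorphically in each of the following cases:

{\rm (a)} $\partial D$ is not a real analytic hypersurface,

{\rm (b)} $K=\varnothing$.
\end{Theorem}

\begin{Theorem}\label{MER}
Let $\partial G$ be of class $\mathcal C^2$. Then the following conditions are
equivalent:

{\rm (i)} every separately meromorphic function extends holomorphically,

{\rm (ii)} the pair $(G,D)$ is not exceptional.
\end{Theorem}

Case (E2) does occur for domains $D$ which are not balls (Remark \ref{EXA}).
Theorem \ref{SING}(a) is sharp (Remark \ref{EXA}). It gives, in a stronger
form, Conjecture~2 of \cite{Din1999b} in the case where $K\subset D$ and the
extensions are uniformly bounded. Part (b), a by-product, is the
Globevnik--Stout conjecture.

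Several ideas are borrowed. Differentiating the extensions with respect to the
line in order to reach the Schwarz function follows Dinh. The shock wave
equation \eqref{burg} plays a similar role in \cite{DolHen1997}. Lifting the
discs to a real hypersurface in a complex threefold is the method of
\cite{BarTumZam2007}. The system \eqref{chain} is an analogue of Bukhgeim's
system in tomography (cf.~\cite{SadTam2013}), and step (2) of Section 4 adapts
the Hoffman--Singer proof of Wermer's maximality theorem.

\section{Auxiliary results.}

In affine coordinates $p=(z,w)\in\CC\times\CC^{n-1}$ we identify the line
$\{w=az+b\}$ with $(a,b)$, and we use $z$ as a coordinate on it. A pair
$(p,\ell)$ with $p\in\ell$ has coordinates $(z,w,a)$. In these coordinates the
Cauchy--Riemann operator along the lines is
$$
L:=\partial_{\bar z}+\sum_j\bar a_j\partial_{\bar w_j}.
$$
Area measure is denoted by $dA$.

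\begin{Remark}\label{CL}
We use the following classical facts.

(a) (Hartogs lemma.) Let $U'\subset U\subset\CC$ be discs and let $P$ be a
ball centered at $0\in\CC^k$. Let $A$ be the intersection of $P$ with an open
convex cone with vertex $0$, or with the subspace $\{(w,\bar w)\}$. If
$g\in\CO(U'\times P)$ and $g(\cdot,t)$ extends holomorphically to $U$ for each
$t\in A$, then these extensions come from one function holomorphic near
$U\times(A\cup\{0\})$. This is a case of the cross theorem
(\cite{JarPfl2003}, Th.~1.1, $M=\varnothing$), because the relative extremal
function of $A$ vanishes on $A\cup\{0\}$.

(b) (Kronecker.) Let $\phi$ be holomorphic near a smooth Jordan curve
$\gamma$. Then $\phi$ continues meromorphically inside $\gamma$ with exactly
$d$ poles iff the matrix $(\int_\gamma\phi\,z^{j+k}dz)_{j,k\geq0}$ has rank
$d$. In that case its leading $d\times d$ minor is non-zero, and the monic
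polynomial whose zeros are the poles is given by Cramer's rule. In particular,
having at most $d$ poles is a closed condition.

(c) (Walsh--Lebesgue, Mergelyan, Eilenberg; \cite{Gam1969}, \cite{Bur1979}.)
Let $C\subset\CC$ be compact. Assume that $\CC\setminus C$ has two components,
each with boundary $C$, and let $\Delta$ be the bounded one. Then real parts
of polynomials are dense in $\mathcal C(C,\mathbb R)$, and polynomials are
dense in $\CO(\Delta)\cap\mathcal C(\overline\Delta)$. Every zero-free
continuous function on $C$ equals $(a-c)^ke^{\phi(a)}$ with $c\in\Delta$ and
$\phi$ continuous. The integer $k$ depends only on the function; we call it
the {\it index}.

(d) Let $v$ be continuous near a boundary point of a convex domain
$U\subset\CC$. Assume that $\partial_{\bar z}v$ is bounded and $v=0$ outside
$U$. Then $v=O(\dist(\cdot,\partial U))$ near that point.

Indeed, second differences with step $h$ of the Cauchy kernel have $L^1$ norm
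$O(|h|)$. Hence $v(z+h)+v(z-h)-2v(z)=O(|h|)$. If $z\in\partial U$ and
$z+h\in U$, then $z-h\notin U$.

(e) Let $\sigma$ and $B\not\equiv0$ be holomorphic in a one-sided annular
neighborhood of a closed convex curve $\Gamma$, with $\sigma$ bounded. Let
$\phi$ be continuous near $\Gamma$. If $B\cdot(\sigma-\phi)\to0$ at almost
every point of $\Gamma$, then $\sigma$ is continuous up to $\Gamma$ and equals
$\phi$ there.

Indeed, $\sigma$ has non-tangential limits almost everywhere. Where the limit
differs from $\phi$, the function $B$ has limit $0$. By the Luzin--Privalov
theorem this happens only on a null set. So the bounded function $\sigma$ has
continuous boundary values.

(f) (E.~E.~Levi.) Let $W=\{\tau>0\}$, where $\tau\in\mathcal C^2$ and
$d\tau\neq0$. If a holomorphic disc $\phi$ satisfies $\tau(\phi(0))=0$ and
$\tau(\phi(\zeta))\geq c|\zeta|^2$ with $c>0$, then every function holomorphic
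in $W$ extends across $\phi(0)$.

(g) A holomorphic function which is algebraic in each variable is algebraic
(\cite{BocMar1948}, Ch.~IX). If an irreducible variety is mapped onto $\PP^n$
by a morphism, then the preimage of a generic line is reduced and irreducible
(Bertini; \cite{Jou1983}, \S6).

(h) (Cf.~\cite{AhaSha1976}, \cite{Gus1983}.) Let $U\subset\CC$ be bounded by a
real analytic Jordan curve. Its {\it Schwarz function} $S$ is the function
holomorphic near $\partial U$ with $S=\bar z$ on $\partial U$. One calls $U$ a
{\it quadrature domain} if $S$ continues meromorphically to $U$, say with $d$
poles. Here $d\geq1$, since $\int_{\partial U}\bar z\,dz\neq0$. Put
$\iota(z,s):=(\bar s,\bar z)$. The graph of $S$ over $\overline U$ and its
image under $\iota$ form an irreducible compact curve
$Z\subset\PP^1\times\PP^1$, parametrized by the double of $U$. A generic large
value of $s$ is taken at $d$ distinct points of the graph and nowhere on its
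mirror image. So $Z$ has bidegree $(d,d)$ and the parametrization is
generically injective. If $z\in U$ and $(z,\bar z)\in Z$, then this point lies
on both halves. Hence $S(z)=\bar z$, and there are only finitely many such $z$.
\end{Remark}

\begin{Lemma}\label{GEO}
Let $n=2$, $H:=\{\Im z>0\}$, and $H\cap\overline G=\varnothing$. For $p\in H$
let $\Delta_p$ (resp.\ $C_p$) be the set of slopes $a$ of the lines through
$p$ which belong to $\Omega$ (resp.\ $\Sigma$).

{\rm (a)} The sets $C_p$, $\Delta_p$ are as in Remark \ref{CL}(c), and they
are bounded locally uniformly in $p$.

{\rm (b)} $\Omega$ has Lipschitz boundary $\Sigma$.

{\rm (c)} For every $n$, the lines from a non-empty open subset of $\Sigma$
cover a set with interior points.
\end{Lemma}

\begin{proof}
(a) The map $p'\mapsto(w'-w)/(z'-z)$ sends $G$ onto $\Delta_p$ and
$\overline G$ onto $\overline\Delta_p$. So $\Delta_p$ is a bounded domain with
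boundary $C_p$. By the Hahn--Banach theorem, the lines through $p$ which miss
$\overline G$ (resp.\ $G$) are the lines $p+\ker\lambda$, where $\lambda\neq0$
is a linear form with $\Re\lambda(\cdot-p)>0$ (resp.\ $\geq0$) on
$\overline G$. The forms of the first kind make up a non-empty convex cone,
which is dense among those of the second kind. Thus
$\PP^1\setminus\overline\Delta_p$ is connected and has boundary $C_p$.

(b) After a translation, $0\in G$. For fixed $a$ the set
$\{b:(a,b)\in\Omega\}=\{w-az:(z,w)\in G\}$ is a bounded convex neighborhood of
$0$. It depends on $a$ in a Lipschitz way. So its radial function is locally
Lipschitz in $(a,\arg b)$.

(c) Let $\ell\in\Sigma$ and $p\in\ell\setminus\overline G$. Apply (a) in a
plane through $\ell$ which meets $G$. Arbitrarily near $\ell$ there are lines
through $p$ which meet $G$, and others which miss $\overline G$. Both
properties survive small translations. So every point near $p$ lies on a
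tangent line near $\ell$.
\end{proof}

\begin{Lemma}\label{CONT}
Let $f\in\mathcal C(\partial D)$ have extensions $f_\ell$ outside $K$ with
$|f_\ell|\leq M$ for all $\ell$ in a set $\mathcal E\subset\Omega\cup\Sigma$.
Then $F(p,\ell):=f_\ell(p)$ is continuous on
$\{\ell\in\mathcal E,\ p\in\overline{D_\ell}\setminus K\}$, and the boundary
values are attained uniformly in $\ell$.
\end{Lemma}

\begin{proof}
Let $p_1\in\Gamma_\ell$. Take an isometric coordinate $\zeta$ on $\ell$,
centered at $p_1$, with $\Re\zeta>0$ on $D_\ell$. Let $\omega$ be the modulus
of continuity of $f$. For $r<\dist(K,\partial D)$ the maximum principle gives
$$
|f_\ell-f(p_1)|\leq\omega(r)+2M\sqrt{2/r}\,\Re\sqrt\zeta
\quad\text{on } D_\ell\cap\{|\zeta|<r\}.
$$
Hence, if $\ell_k\to\ell$ in $\mathcal E$, every normal limit of
$(f_{\ell_k})$ has boundary values $f$, and so equals $f_\ell$.
\end{proof}

\begin{Lemma}\label{ANA}
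Let $F(z,w,a)$ be continuous on an open set and antiholomorphic in $a$, with
$LF=0$. Then locally $F=\widetilde F(z,w,\bar a,\bar b)$, where $b=w-az$ and
$\widetilde F(z,w,\alpha,\beta)$ is holomorphic.
\end{Lemma}

\begin{proof}
Differentiating $LF=0$ gives
\begin{equation}\label{comm}
L\partial_{\bar a}^\nu F=-\sum_j\nu_j\,\partial_{\bar w_j}
\partial_{\bar a}^{\nu-e_j}F .
\end{equation}
Hence $L^k\partial_{\bar a}^\nu F=(-1)^kk!\,\partial_{\bar w}^\nu F$ for
$|\nu|=k$, and the right side is holomorphic along the lines. Integrate along
a line against $(r^2-|\zeta|^2)^k$, and integrate by parts:
$$
\partial_{\bar w}^\nu F(p,a)=\frac{(-1)^k(k+1)}{\pi r^{2k+2}}
\int_{|\zeta|<r}\zeta^k\,(\partial_{\bar a}^\nu F)(p+\zeta(1,a),a)\,dA(\zeta).
$$
This is justified by first mollifying $F$ in $p$. By the Cauchy inequalities
in $a$, the derivatives $\partial_{\bar w}^\nu F$ are continuous and locally
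bounded by $C^{|\nu|+1}\nu!$. So the series
$\sum_\nu\partial_{\bar w}^\nu F\cdot(\beta-\bar b)^\nu/\nu!$ converges for
$\beta$ near $\bar b$. Its sum is annihilated by $\partial_{\bar w_j}$, $L$,
$\partial_{a_j}$, $\partial_{\bar\beta_j}$. Thus it is holomorphic in
$(z,w,\bar a,\beta)$.
\end{proof}

\section{Exceptional pairs. Corollaries.}

We first prove the implication (i) $\Rightarrow$ (ii) of Theorem \ref{MER}.

\begin{Proposition}\label{EXC}
Let $(G,D)$ be exceptional, with $\partial G$ of class $\mathcal C^2$. Then
$f(p):=\bar p_1$ is separately meromorphic, with at most two poles on each
tangent line, and $f$ does not extend holomorphically.
\end{Proposition}

\begin{proof}
On $\ell\in\Sigma$ take an isometric coordinate $z$ centered at a point of
$\ell\cap\partial G$. Then $r\leq|z|\leq R$ on $\Gamma_\ell$, with $r,R>0$
independent of $\ell$. We claim that, for a suitable center, $1/z$ maps
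$\Gamma_\ell$ onto an ellipse.

In case (E1), $\Gamma_\ell$ is a circle. In case (E2), let $\rho_\ell$ be the
restriction to $\ell$ of the given polynomial. By tangency $\rho_\ell$
vanishes to second order at $0$. So $|\xi|^4\rho_\ell(1/\xi,1/\bar\xi)$ is a
polynomial of total degree at most $2$. This proves the claim if
$\rho_\ell\not\equiv0$. Such lines are dense in $\Sigma$ by Lemma
\ref{GEO}(c), and the claim passes to the limit.

Thus the unit disc is mapped conformally onto $D_\ell$ by a function
$\psi(\zeta)=(c_{-1}/\zeta+c_0+c_1\zeta)^{-1}$ with $|c_j|\leq1/r$. The formula
$S(\psi(\zeta))=\overline{\psi(1/\bar\zeta)}$ extends $\bar z$ with at most
two poles. Moreover, $|S\circ\psi|\leq2R$ on an annulus $1-\eps<|\zeta|<1$
which does not depend on $\ell$. Harnack's inequality, applied to the
supporting functionals of $D$, shows that $\psi(\{|\zeta|\leq1-\eps\})$ stays
in a fixed compact subset of $D$. This gives (*). The last assertion holds
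because $\int_{\Gamma_\ell}\bar z\,dz\neq0$.
\end{proof}

\begin{Remark}\label{EXA}
(a) For small $\eps\neq0$ the zero set of
$$
(|p|^2-1)(|p|^2-4)+\eps\Re p_1^2
$$
consists of two strictly convex real analytic hypersurfaces. They bound a pair
of type (E2). It is not of type (E1), since the section of $D$ by the
$p_1$--axis is not a disc.

(b) Let $\partial D$ and $f$ be real analytic. The lines from the compact set
$\Sigma$ are transversal to $\partial D$. So by the implicit function theorem
$f$ satisfies (*) for some $K$. Hence Theorem \ref{SING}(a) fails for every
real analytic $\partial D$.
\end{Remark}

\begin{Corollary}[Cf.\ Theorem \ref{OLD}]
Let $G\Subset D$ be arbitrary bounded convex domains. If
$f\in\mathcal C(\partial D)$ extends holomorphically to $D_\ell$ for every
$\ell\in\Sigma$, then $f$ extends holomorphically.
\end{Corollary}

\begin{proof}
By the maximum principle, (*) holds with $K=\varnothing$. Apply Theorem
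\ref{SING}(b).
\end{proof}

\begin{Corollary}
Let $\partial D$ be real analytic and let $\partial G$ be of class
$\mathcal C^2$. All sections $D_\ell$, $\ell\in\Sigma$, are quadrature domains
if and only if $(G,D)$ is exceptional.
\end{Corollary}

\begin{proof}
Use Remark \ref{EXA}(b) with $f=\bar p_1$, Theorem \ref{MER}, and the proof of
Proposition \ref{EXC}.
\end{proof}

\begin{Remark}
Two questions are left open. Can the uniform bound be dropped from Definition
\ref{SM}? Does Theorem \ref{MER} remain true if compact polar singular sets
are allowed in place of poles? By Theorem \ref{SING}, the second question
concerns only real analytic $\partial D$.
\end{Remark}

\section{A cross theorem.}

\begin{Theorem}\label{CROSS}
Let $f$ satisfy {\rm (*)} with $\overline G\subset K$. Then $f$ has an
extension $f_\ell$ outside $K$ along every $\ell\in\Omega$, with the same
bound. The function $F(p,\ell):=f_\ell(p)$ is continuous for
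$\ell\in\Omega\cup\Sigma$, $p\in\overline{D_\ell}\setminus K$. For fixed $p$
it is antiholomorphic in $\ell\in\Omega$.
\end{Theorem}

\begin{proof}
It is enough to treat $n=2$. Indeed, the assumption passes to the sections by
planes which meet $G$. The extensions obtained in different planes agree by
uniqueness. Then $F$ is continuous by Lemma \ref{CONT}, and antiholomorphic in
each $a_j$.

Let $n=2$. At first $F$ is defined, and continuous, for $\ell\in\Sigma$. Every
point of $D\setminus K$ lies in an open half-space whose closure misses $K$.
Choose coordinates in which this half-space is $H=\{\Im z>0\}$.

(1) {\it The moments vanish.}

On $H\times\CC$ put $\chi(p,a):=\mathbf 1_\Omega(a,w-az)$ and
$\mu:=\partial_a\chi$. By Lemma \ref{GEO}(b), $\mu_1:=\partial_a\mathbf
1_\Omega$ and $\mu_2:=\partial_b\mathbf 1_\Omega$ are measures carried by
$\Sigma$. In the coordinates $(z,a,b)$ we have $\mu=(\mu_1-z\mu_2)\,dA(z)$ and
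$L=\partial_{\bar z}$. Therefore
\begin{equation}\label{Lmu}
L(F\mu)=0\quad\text{on }(H\cap D)\times\CC.
\end{equation}
Since $\chi$ has bounded support in $a$, we also have
\begin{equation}\label{zero}
\int\psi(p)\,\bar a^k\,d\mu=0,\qquad\psi\in\mathcal C_c(H),\ k\geq0.
\end{equation}
Define measures $m_k$ on $H$ by
$m_k(\psi):=\int_{\{p\in D\}}\psi\,\bar a^kF\,d\mu$. We claim that
\begin{equation}\label{chain}
\partial_{\bar z}m_k+\partial_{\bar w}m_{k+1}=0\quad\text{on }H.
\end{equation}

Take $\phi_\eps\in\mathcal C_c^\infty(D,[0,1])$ with
$|\nabla\phi_\eps|\leq C/\eps$ and $\phi_\eps=1$ at the points of $D$ outside
the layer $\{\dist(\cdot,\partial D)<\eps\}$. Extend $f$ to a continuous
function $\tilde f(p)$ on $\CC^2$. For $\psi\in\mathcal C_c^\infty(H)$,
\eqref{Lmu} and \eqref{zero} give
$$
0=\int\phi_\eps(L\psi)\,\bar a^kF\,d\mu
+\int\psi\,(L\phi_\eps)\,\bar a^k(F-\tilde f)\,d\mu .
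$$
Shrink $D$ by the factor $1-\eps/\dist(G,\partial D)$ towards a point of
$\overline G$. The resulting set misses the layer. So each $D_\ell$,
$\ell\in\Sigma$, meets the layer in a set of area $O(\eps)$. Hence the last
integral is taken over a set of $|\mu|$--measure $O(\eps)$. On this set
$F-\tilde f\to0$ uniformly. Letting $\eps\to0$ we get \eqref{chain}.

By \eqref{chain},
$\partial_{\bar z}^{j+1}m_k=(-\partial_{\bar w})^{j+1}m_{k+j+1}$. So the
projection of $w^i\bar w^jm_k$ to the half-plane $\{\Im z>0\}$ is annihilated
by $\partial_{\bar z}^{j+1}$, and is therefore real analytic. It has bounded
support, so it vanishes. As $i,j$ are arbitrary, $m_k=0$. The powers of $f$
also satisfy (*). Consequently,
\begin{equation}\label{mom}
\int\psi(p)\,\bar a^kF^j\,d\mu=0,\qquad
\psi\in\mathcal C_c(H\cap D),\ j,k\geq0.
\end{equation}

(2) {\it For $p\in H\cap D$ the function $F(p,\cdot)$ extends
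antiholomorphically from $C_p$ to $\Delta_p$.}

Let $\mathcal B$ be the uniform algebra on $C_p$ generated by $\bar a$ and
$F(p,\cdot)$, and let $c\in\Delta_p$. Suppose that $\bar a-\bar c$ is
invertible in $\mathcal B$. Then there is a polynomial $P$ with
$|1-(\bar a-\bar c)P(\bar a,F)|<1/2$ on $C_p$, and hence on $C_{p'}$ for all
$p'$ near $p$. The geometric series and \eqref{mom} give
$\int\psi\,(\bar a-\bar c)^{-1}d\mu=0$ for $\psi$ supported near $p$. But this
integral equals $-\pi\int\psi$, because
$\partial_a(\bar a-\bar c)^{-1}=\pi\delta_c$. This is a contradiction.

So some character of $\mathcal B$ maps $\bar a$ to $\bar c$. It is represented
by a probability measure on $C_p$. By Remark \ref{CL}(c), this measure is the
harmonic measure of $\Delta_p$ at $c$. Let $h$ be the harmonic extension of
$F(p,\cdot)$ to $\Delta_p$. It follows that the harmonic extension of
$\bar aF(p,\cdot)$ is $\bar ah$. Since $h$ and $\bar ah$ are harmonic,
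$\partial_ah=0$. We put $F(p,\cdot):=h$ on $\Delta_p$. This definition does
not depend on the coordinates.

(3) {\it The extension is holomorphic along the lines.}

By Remark \ref{CL}(c), $F(p,\cdot)$ can be approximated on $C_p$ by
polynomials in $\bar a$. Such an approximation persists on $C_{p'}$, and hence
on $\overline\Delta_{p'}$, for $p'$ near $p$. Using partitions of unity we see
that $F$ is a locally uniform limit of sums $\sum\psi_i(p)P_i(\bar a)$. So $F$
is continuous and $\partial_a(F\chi)=F\mu$. The operators $L$ and $\partial_a$
commute, so \eqref{Lmu} gives $\partial_aL(F\chi)=0$. As $L(F\chi)$ has
bounded support in $a$, it vanishes. Thus $F(\cdot,\ell)$ is holomorphic for
$\ell\in\Omega$. The maximum principle on $\Delta_p$ gives both the bound and
the boundary values.
\end{proof}

\section{Proof of Theorem 1.3.}

Replace $K$ by the convex hull of $K\cup\overline G$, put $V:=D\setminus K$,
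and let $F$ be as in Theorem \ref{CROSS}. The set
$\CW:=\{(p,\ell):\ell\in\Omega,\ p\in\ell\cap V\}$ is connected, being an
image of $V\times G$. By Lemma \ref{ANA}, $F$ is real analytic on $\CW$.

Call $\ell\in\Omega$ {\it active} if the differential of $F(p,\cdot)$ at
$\ell$ is non-zero for some $p\in\ell\cap V$. The set of active lines is open,
and it is either empty or dense in $\Omega$. If it is empty, then $F$ depends
only on $p$. It is then holomorphic on $V$, and the Hartogs extension theorem
shows that $f$ extends holomorphically.

So assume that active lines exist. We show that $\partial D$ is real analytic
and that the original set $K$ was not empty.

(1) {\it Active sections have a Schwarz function.}

Let $\ell$ be active; say $u:=\partial_{\bar a_1}F\not\equiv0$ on
$\ell\cap V$. For $p$ near $p_1\in\partial D$ the function $F(p,\cdot)$ is
uniformly close to $f(p_1)$. By the Cauchy inequalities, its derivatives of
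positive order in $\bar a$ tend to $0$ at $\partial D$. In particular,
$u\to0$ on $\Gamma_\ell$. By \eqref{comm}, the function
$B:=Lu=-\partial_{\bar w_1}F$ is holomorphic on $\ell\cap V$. We have
$B\not\equiv0$, since otherwise $u$ would be holomorphic and thus zero. Put
\begin{equation}\label{schw}
S_\ell:=\bar z-u/B=\widetilde F_{\alpha_1}/\widetilde F_{\beta_1}.
\end{equation}
This function is meromorphic on $\ell\cap V$. We claim that
\begin{equation}\label{omit}
\overline{S_\ell(z)}\notin\ell\cap G\quad\text{whenever } B(z)\neq0 .
\end{equation}

To prove this we pass to a plane through $\ell$, so we may assume $n=2$. An
affine change of coordinates multiplies $u$ by a constant and does not affect
\eqref{omit}. Fix a point of $\ell\cap G$ and a point of $\ell\cap V$. Choose
coordinates in which $\ell=\{w=0\}$, the first point is $0$, and the second
lies in a half-space $H=\{\Im z>c\}$, $c>0$, whose closure misses $K$.

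On $H$ we may use the coordinates $z$ and $a=w/z$. Put
$F_k:=(\partial_{\bar a}^kF)(z,az,a)$ and
$$
\eta:=2\bar z^{-3}F_1\,d\bar z-\bar z^{-2}F_2\,d\bar a
\quad\text{on } H\cap D.
$$
With $g:=(\partial_{\bar w}\partial_{\bar a}F)(z,az,a)$ we have
$\partial_{\bar a}F_1=F_2+\bar zg$, and $\partial_{\bar z}F_2=-2g$ by
\eqref{comm}. Hence $\bar\partial\eta=0$. Extended by zero, $\eta$ is
continuous on $H$. It remains $\bar\partial$--closed, because the cut-off
functions $\phi_\eps$ have gradients bounded in $L^1$.

Write $\eta=\eta_1d\bar z+\eta_2d\bar w$ and put
$$
N(z,w):=\frac1\pi\int\frac{\eta_2(z,t)}{w-t}\,dA(t).
$$
As usual, $N$ is continuous and $\bar\partial N=\eta$. The function $N$ is
holomorphic on the connected set $H\setminus\overline D$ and vanishes for large
$|z|$. So $N=0$ on $H\setminus D$. The function $v:=N(\cdot,0)$ satisfies
$\partial_{\bar z}v=2\bar z^{-3}u$, with $u$ extended by zero.

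Let $\delta:=\dist(\cdot,\Gamma_\ell)$. By Remark \ref{CL}(d), $v=O(\delta)$
near each point of $\Gamma_\ell\cap H$. The identity
$\int_{|\zeta-z|=r}u\,d\zeta=2\pi ir^2B(z)$ gives $B=o(1/\delta)$. The
functions
$$
B_-:=\bar zB-u,\qquad B_+:=\bar z^{-1}B+\bar z^{-2}u+v
$$
are holomorphic on $D_\ell\cap H$, and
$$
B_-B_+-B^2=B_-v-\bar z^{-2}u^2\longrightarrow0
\quad\text{on }\Gamma_\ell\cap H.
$$
Therefore $B_-B_+=B^2$. So $S_\ell=B_-/B$ does not vanish where $B\neq0$,
which proves \eqref{omit}.

Now take any coordinate on $\ell$ with $0\in G$. By \eqref{omit}, the function
$\sigma:=1/S_\ell$ is bounded outside a discrete set, and hence is holomorphic
on $\ell\cap V$. The bound depends only on $\dist(0,\ell\cap\partial G)$. We
have
\begin{equation}\label{priv}
B\cdot(\sigma-1/\bar z)=u\sigma/\bar z .
\end{equation}
By Remark \ref{CL}(e), $\sigma$ is continuous up to $\Gamma_\ell$, and
$S_\ell=\bar z$ there.

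(2) {\it Every point $p_1\in\partial D$ lies on an active line.}

Suppose not. Along the lines from $\Omega$ through $p_1$ we then have
$\partial_{\bar a_j}F=0$. By \eqref{comm} and $LF=0$, also
$\partial_{\bar w_j}F=\partial_{\bar z}F=0$ there. Let $\ell(p)$ be the line
joining $p$ and $p_1$. Then $h(p):=F(p,\ell(p))$ is holomorphic where it is
defined. In particular, it is holomorphic in $D$ near another point
$p_2\in\partial D$ of such a line, and has boundary values $f$ there. By
boundary uniqueness, $f_\ell=h$ near $p_2$ for all $\ell\in\Omega$. So $F$
does not depend on $\ell$ on an open subset of $\CW$, which is a
contradiction.

(3) {\it $\partial D$ is real analytic.}

Let $p_1=(z_1,0)\in\partial D$ lie on the active line $\{w=0\}$, with
$0\in G$. We index the nearby parallel lines, which are active, by $w$. Let
$\psi_w$ map the unit disc conformally onto $D_w$, with $\psi_w(0)=0$ and
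$\psi_w'(0)>0$. Lemma \ref{CONT} applies to the extensions $1/S_w$ of
$1/\bar z$. Hence the functions $S_w\circ\psi_w$ are uniformly bounded on a
fixed annulus $r<|\zeta|<1$. The formula
$$
\psi_w(\zeta):=\overline{S_w(\psi_w(1/\bar\zeta))}
$$
continues $\psi_w$ to $|\zeta|<1/r$ with a uniform bound. By the theorems of
Carath\'eodory and Vitali, $\psi_w\to\psi_0$ there as $w\to0$. Since $D_0$ is
convex, $\psi_0'\neq0$ on the unit circle. So for small $w$ the maps $\psi_w$
are univalent on a fixed disc of radius greater than $1$. By the same formula,
all $S_w$ continue holomorphically to a fixed disc $U$ centered at $z_1$.

Near a point of $U\cap V$ where $B\neq0$, formula \eqref{schw} expresses
$S_w(z)$ as a holomorphic function of $(z,w,\bar w)$. By Remark \ref{CL}(a),
$S_w(z)$ is real analytic near $p_1$. The function $S_w(z)-\bar z$ vanishes on
$\partial D$, and its real or imaginary part has non-zero gradient. Thus the
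topological hypersurface $\partial D$ is locally contained in, and hence equal
to, a real analytic hypersurface. This proves (a).

(4) {\it The case $K=\varnothing$.}

Now $V=D\setminus\overline G$. Passing to a suitable plane through an active
line, we may assume $n=2$. Let $p_0\in\partial G$ be a point with a unique
supporting hyperplane. Then exactly one tangent line $\ell_0$ passes through
$p_0$. As $p\to p_0$, all tangent lines through $p$ tend to $\ell_0$. By Lemma
\ref{CONT} with $K=\varnothing$ and the maximum principle on $\Delta_p$, the
function $F(p,\cdot)$ tends uniformly to $f_{\ell_0}(p_0)$. Hence, on a line
from $\Omega$ through $p_0$, we have $u\to0$ at $p_0$.

Almost every point of $\partial G$ is of this kind. By Fubini's theorem there
is an active line $\ell$ on which $u\to0$ at almost every point of
$\ell\cap\partial G$. By \eqref{priv} and Remark \ref{CL}(e),
$\sigma=1/\bar z$ on both boundary curves of the ring $R:=\ell\cap V$. By the
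argument principle, $\sigma$ has no zeros. So
$$
0=\int_{\partial R}\frac{dz}\sigma=\int_{\partial R}\bar z\,dz
=2i\int_RdA .
$$
This contradiction proves (b). \qed

\section{Proof of Theorem 1.4.}

In view of Proposition \ref{EXC}, we assume that some separately meromorphic
$f$ does not extend holomorphically, and we show that $(G,D)$ is exceptional.
By Section 5, active lines are dense in $\Omega$, and $D$ has a real analytic
defining function $\varrho(p,\bar p)$.

Suppose that $\ell_0=\{w=0\}$ meets $D$. This line is transversal to
$\partial D$. So the equation
$$
\varrho(z,w,s,\alpha s+\beta)=0
$$
defines a holomorphic function $s=\BS(z,w,\alpha,\beta)$ for small
$w,\alpha,\beta$ and for $z$ in an annular neighborhood $R$ of
$\Gamma_{\ell_0}$. The Schwarz function of a nearby section is
$S_\ell(z)=\BS(z,az+b,\bar a,\bar b)$. We write $S_0:=S_{\ell_0}$. For $n=2$,
implicit differentiation gives
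\begin{equation}\label{burg}
\BS_\alpha=\BS\,\BS_\beta .
\end{equation}

(1) {\it A criterion for algebraicity. Suppose that for all $\ell$ in a
non-empty open set of lines meeting $D$, a non-zero polynomial of bidegree at
most $(d,d)$ vanishes on $\Gamma_\ell$. Then an irreducible real polynomial
$\rho$ of bidegree $(m,m)$, $m\leq d$, vanishes on $\partial D$.}

Take $\ell_0$ in this set and work near a point of $\Gamma_{\ell_0}$. The
functions $z^j\BS(z,az+b,\alpha,\beta)^k$, $0\leq j,k\leq d$, are linearly
dependent when $(\alpha,\beta)=(\bar a,\bar b)$. Their Wronskian is
holomorphic, so they are dependent for all small $(a,b,\alpha,\beta)$.

Write $\xi=(s,y)$. The hypersurface $\{\varrho(p,\xi)=0\}$ is the graph
$s=h(p,y):=\BS(p,0,y)$. For fixed $y$ the function $h$ is algebraic on all
lines near $\ell_0$. By Remark \ref{CL}(g) it is algebraic in $p$. So its
level sets $\{p:\varrho(p,\xi)=0\}$ are algebraic. Since $\varrho$ is real,
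the same holds for the sets $\{\xi:\varrho(p,\xi)=0\}$. Thus $h$ is algebraic
in $y$ as well, and hence algebraic.

Let $\rho$ be an irreducible polynomial which is zero on the graph of $h$. By
symmetry we can take it real, of some bidegree $(m,m)$, $m\geq1$. It vanishes
on the connected real analytic manifold $\partial D$, and it divides every
polynomial vanishing there. Apply Bertini's theorem to its zero set in
$\PP^n\times\PP^n$, for one projection and then for the other. It shows that
the restriction of $\rho$ to a generic product of two lines is irreducible of
bidegree $(m,m)$. By the linear dependence above, $m\leq d$.

If $m=1$, then (E1) holds. Indeed, take a point of $D$ where $\rho\neq0$. On
every line through it $\rho$ vanishes on a closed curve. So the Hermitian part
of $\rho$ is definite.

\medskip

In steps (2)--(6) we assume that $n=2$.

(2) {\it Regular tangent lines.}

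Let $r$ be a $\mathcal C^2$ defining function of $G$. Call $\ell\in\Sigma$
{\it regular} if the real Hessian of $r|_\ell$ is positive definite at a point
of contact. That point is then unique. The map which sends $p\in\partial G$ to
the tangent line at $p$ is of class $\mathcal C^1$. By convexity, a null
vector of the above Hessian lies in the kernel of its differential. By the
area formula, the non-regular lines form a compact set of three-dimensional
measure zero. So by Lemma \ref{GEO}(b), the regular lines form an open dense
subset of $\Sigma$.

For a regular $\ell_0$ we use {\it adapted coordinates}: $\ell_0=\{w=0\}$, the
point of contact is $0$, and $r=-\Re w+O(|p|^2)$. For small $(a,b)$ the
function $r(z,az+b)$ has a unique minimum near $z=0$. Denote the point where
it is attained by $z_0(a,b)$ and its value by $-\tau(a,b)$. Then $z_0$ is of
class $\mathcal C^1$, $\tau_b=-r_w$, and $\tau_a=z_0\tau_b$. So $\tau$ is of
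class $\mathcal C^2$, and near $\ell_0$
$$
\Omega=\{\tau>0\},\qquad\tau=\Re b+O(|a|^2+|b|^2).
$$
The point of contact defines a local $\mathcal C^1$ diffeomorphism of $\Sigma$
onto $\partial G$.

(3) {\it $F$ continues across $\Sigma$.}

Let $\ell_0$ be regular, in adapted coordinates. Take $R$ so thin that
$R':=R\cap D$ misses $K$ and the functions $z$, $S_0$, $e:=S_0-\bar z$ have no
zeros on $R'$. The width of $R$ may be kept fixed when $\ell_0$ varies a
little. Put
$$
y:=\bar aS_\ell(z)+\bar b=\bar w+\bar a(S_\ell(z)-\bar z).
$$
Since $e\neq0$, the map $(z,w,a)\mapsto(z,w,y)$ is a real analytic
diffeomorphism near $R'\times\{0\}$. It transforms $\CW$ into an open set $W$,
and $F$ into a function $\CF$ which is continuous up to $\partial W$. By
\eqref{schw} and \eqref{burg}, modulo $dz$ and $dw$,
$$
dF=\widetilde F_\beta\,(S_\ell\,d\bar a+d\bar b),\qquad
dy=(1+\bar a\,\BS_\beta)(S_\ell\,d\bar a+d\bar b).
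$$
Hence $\CF$ is holomorphic on $W$. To first order in $(w,y)$ we have
$a=(\bar y-w)/\bar e$. So $W=\{\tau>0\}$, where
\begin{equation}\label{tau}
\tau=\Re\big(\theta\cdot(w+\kappa y)\big)+O(|w|^2+|y|^2),\qquad
\theta:=\frac{\overline{S_0}}{\bar e},\quad
\kappa:=-\frac{\bar z\,\bar e}{\overline{S_0}\,e}.
\end{equation}

The function $\kappa$ is not holomorphic on $R'$. Indeed,
$\kappa S_0/z=-\bar g/g$ with $g:=1/\bar z-1/S_0$. If $\kappa$ were
holomorphic, this unimodular function would be constant. Then $cg$ would be
real for some $c\neq0$. So the holomorphic function $\bar c/z+c/S_0$ would be
real, hence constant. Thus $1/z$ would map the Jordan curve $\Gamma_{\ell_0}$
into a real line, which is impossible.

Take $z_1\in R'$ with $\kappa_{\bar z}(z_1)\neq0$, and take $c$ with
$c\,\theta(z_1)\kappa_{\bar z}(z_1)=1$. On the disc
$$
\zeta\longmapsto\big(z_1+\zeta,\
-\eps c\zeta(\kappa(z_1)+\kappa_z(z_1)\zeta),\ \eps c\zeta\big)
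$$
we have $\tau=\eps|\zeta|^2+O(\eps|\zeta|^3+\eps^2|\zeta|^2)$. By Remark
\ref{CL}(f), $\CF$ extends holomorphically across $(z_1,0,0)$.

By \eqref{tau}, each point of $R'$ is the center of a disc $U$ such that
$U\times A\subset W$ for some truncated open cone $A$ with vertex $0$. If
$\CF$ extends across one point of $U\times\{0\}$, then by Remark \ref{CL}(a)
it extends across all of them. As $R'$ is connected, $\CF$ is holomorphic near
$R'\times\{0\}$.

(4) {\it Generic tangent sections are quadrature domains.}

The derivative $\CF_y$ cannot vanish on an open piece of $\partial W$.
Otherwise it would vanish on an open set, and $F$ would not depend on $\ell$
there. The condition $\CF_y\neq0$ means that the continued function
$F(p,\cdot)$ has non-zero differential, so it does not depend on the
coordinates. Hence $\CF_y(\cdot,0,0)\not\equiv0$ for an open dense set of
regular lines $\ell_0$. By Remark \ref{CL}(b) and Baire's theorem, we may pass
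to a smaller open dense set on which the number of poles of $f_\ell$ is
locally bounded.

Take such a line $\ell_0$, and a Jordan curve $\gamma\subset R'$ parallel to
$\Gamma_{\ell_0}$. For $\ell\in\Sigma$ near $\ell_0$ and $z$ near $\gamma$ we
have
$$
f_\ell(z)=\CF(z,az+b,\bar aS_\ell(z)+\bar b).
$$
The difference quotients of this family along $\Sigma$ have a bounded number
of poles. By Remark \ref{CL}(b), its derivatives along $\Sigma$ continue
meromorphically inside $\gamma$. The complexified tangent space of $\Sigma$ at
$\ell_0$ is spanned by $\partial_a$, $\partial_{\bar a}$, and
$\partial_b-\partial_{\bar b}$. So
$$
z\,\CF_w,\qquad S_0\,\CF_y,\qquad\CF_w-\CF_y,
$$
evaluated at $(z,0,0)$, continue meromorphically inside $\gamma$. Then so do
$\CF_y$ and $S_0$.

Applying Baire's theorem once more, we obtain an open dense set
$\Sigma^*\subset\Sigma$ of regular lines on which $S_\ell$ is meromorphic in
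$D_\ell$ with a locally constant number $d(\ell)$ of poles.

(5) {\it For each value $d$ of $d(\cdot)$ on $\Sigma^*$, the assumption of
{\rm (1)} holds.}

Let $U\subset\Sigma^*$ be a small open set on which $d(\ell)=d$. Consider the
minors of order $d+1$ of the matrix associated with $S_\ell$ in Remark
\ref{CL}(b). They are real analytic in $\ell$ in a neighborhood of $U$ in the
space of all lines, and they vanish on $U$. If they all vanish identically, we
conclude by Remark \ref{CL}(h).

Otherwise some derivative of one of them vanishes on $U$ and has non-zero
gradient at a point of $U$. After shrinking, $U$ is a real analytic
hypersurface. Fix $\ell_0\in U$ and adapted coordinates. The complexification
of $U$ is a complex hypersurface
$$
T=\{t=(a,b,\alpha,\beta):\ b+\beta+O(|t|^2)=0\}.
$$
For $t\in T$ near $0$ the matrix associated with
$S(t,z):=\BS(z,az+b,\alpha,\beta)$ has rank $d$. By Remark \ref{CL}(b), $S$
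continues to a holomorphic map into $\PP^1$, defined near
$\{0\}\times\overline{D_{\ell_0}}$ in $T\times\CC$.

For $z\neq0$ the map $T\ni t\mapsto(az+b,\alpha,\beta)$ is biholomorphic near
$t=0$. Therefore $\BS$ continues, as a holomorphic map into $\PP^1$, to a
neighborhood of $(\overline{D_{\ell_0}}\setminus\{0\})\times\{0\}$, and
\eqref{burg} persists. In particular, for any $\eps>0$ and {\it all} lines
$\ell$ close enough to $\ell_0$, the function $S_\ell$ is meromorphic on
$D_\ell\setminus\{|z|<\eps\}$. It remains to see what happens near $z=0$.

{\it First case: $S_\ell(z_0(\ell))\neq\overline{z_0(\ell)}$ for some
$\ell\in U$.}

Take this line as $\ell_0$. Choose $\eps$ so that $S_0$ has no zeros in
$|z|\leq2\eps$ and no poles in $0<|z|\leq2\eps$. Given a line $(a,b)$ near
$\ell_0$, consider the equations
$$
t=(a,b,\alpha,\beta)\in T,\qquad
\alpha-\bar a+\frac{\beta-\bar b}{S(t,z)}=0 .
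$$
By the implicit function theorem they determine small holomorphic functions
$\alpha(z)$, $\beta(z)$ on $|z|\leq2\eps$. The function $s(z):=S(t(z),z)$ is
meromorphic there. For $|z|\geq\eps$ we have
$$
s=\BS(z,az+b,\alpha,\beta),\qquad\alpha s+\beta=\bar as+\bar b .
$$
By \eqref{burg}, if $\BS(p,\cdot,\cdot)$ takes the value $s$ at one point of a
line $\{\alpha s+\beta=\text{const}\}$, then it is constant on that line.
Hence $s=S_\ell$ for $\eps\leq|z|\leq2\eps$. So $S_\ell$ is meromorphic in all
of $D_\ell$. It is uniformly close to $S_0$ in the spherical metric, so it has
$d$ poles. We conclude by Remark \ref{CL}(h).

{\it Second case: $S_\ell(z_0(\ell))=\overline{z_0(\ell)}$ for all
$\ell\in U$.}

On $U$ the quotient $z_0=\tau_a/\tau_b$ may be computed from any defining
function, so it is real analytic. By (2), $\partial G$ is real analytic near
$0$, and we take $r=r(p,\bar p)$ real analytic there. Consider
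$$
\Psi(t,z):=(z,\ az+b,\ S(t,z),\ \alpha S(t,z)+\beta).
$$
For $z\in R$ this map takes values in $\{\varrho=0\}$. So its rank is at most
$3$ everywhere. Its restriction to the complexification of $\{z=z_0(\ell)\}$
is an immersion onto a neighborhood of $0$ in $\{r=0\}$. By the rank theorem,
$r\circ\Psi=0$ near $(0,0)$. Put
$r_\ell(z,s):=r(z,az+b,s,\bar as+\bar b)$. It follows that, on any fixed small
compact ring around $z=0$,
$$
r_\ell(z,S_\ell(z))=0\quad\text{for all lines $\ell$ near $\ell_0$.}
$$

Since $\ell_0$ is regular, the curve $\{r_{\ell_0}=0\}$ has an ordinary double
point at the origin, and has no other points of the form $(z,\bar z)$ nearby.
So $\iota$ interchanges its two branches. One of them is the graph of $S_0$.
Fix a small ball $P$ centered at the origin, with boundary transversal to both
branches. For $\ell$ near $\ell_0$, the curve $\{r_\ell=0\}$ consists near
$\partial P$ of two annuli. One lies in the graph of $S_\ell$, and the other
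is its image under $\iota$.

The first annulus meets $\partial P$ in a Jordan curve. Let $E$ be the part of
the graph of $S_\ell$ between this curve and the curve over $\Gamma_\ell$,
both included. Then
$$
E\cup\iota(E)\cup(\{r_\ell=0\}\cap P)
$$
is a compact analytic curve in $\PP^1\times\PP^1$, invariant under $\iota$. A
generic large value of $s$ is taken on it $d$ times. So it is algebraic of
bidegree $(d,d)$, as required.

(6) {\it The degree is at most two.}

By (1) and (5), $\partial D$ has an irreducible real equation $\rho$ of
bidegree $(m,m)$, and $m\leq d(\ell)$ on $\Sigma^*$. By Lemma \ref{GEO}(c) we
may shrink $\Sigma^*$, keeping it open and dense, so that the restriction
$\rho_\ell(z,s)$ is non-zero for $\ell\in\Sigma^*$. This restriction is zero
on the curve $Z_\ell$ of Remark \ref{CL}(h). Hence $d(\ell)=m$, and
$\rho_\ell$ is an irreducible equation of $Z_\ell$.

Put $Y:=\{p:\rho(p,\bar p)=0\}$. Since $\rho$ is irreducible, the set of
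points of $Y$ with $d\rho=0$ has dimension at most $2$. The set
$Y\cap(D\setminus\overline G)$ also has dimension at most $2$. Indeed, a
smooth three-dimensional piece of it would be transversal to some tangent
line. It would then meet a line from $\Sigma^*$ along a curve, contrary to
Remark \ref{CL}(h). Put
$$
O:=(D\setminus Y)\cup\{p\in\partial D: d\rho(p)\neq0\}.
$$

By Remark \ref{CL}(b), for every $\ell\in\Sigma$ the function $S_\ell$ is
meromorphic in $D_\ell$ with at most $m$ poles, and
$\rho_\ell(z,S_\ell(z))=0$. We check that $S_\ell(z)\in\PP^1$ is continuous in
$(p,\ell)$ for $p\in O$, $\ell\in\Sigma$. This is clear near $\partial D$. Let
$\ell_k\to\ell$. Multiply $S_{\ell_k}$ by its monic denominator and use the
maximum principle. Along a subsequence, $S_{\ell_k}\to S_\ell$ locally
uniformly outside a finite set. Near a point $p=(z,w)\notin Y$ the functions
$1/(S_{\ell_k}(\cdot)-\bar z)$ are uniformly bounded, so the convergence holds
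there too.

For $p\in O$ and a tangent line $\ell\ni p$, the polynomial
$\rho_\ell(z,\cdot)$ has $m$ roots in $\PP^1$. One of them is $S_\ell(z)$. The
conjugates of the others define an unordered tuple of points
$q_1,\dots,q_{m-1}$ of $\ell$, which depends continuously on $(p,\ell)$. For
$\ell\in\Sigma^*$ and generic $p$ these roots come from the mirror image of
the graph of $S_\ell$, so $q_j\in D$. Hence $q_j\in\overline D$ always.
Moreover, $q_j\neq p$. This is clear for $p\notin Y$, and for
$p\in\partial D$ the root $S_\ell(z)=\bar z$ is simple.

Fix $p_0\in\partial G$. Choose new coordinates with $p_0=0$ and
$G\subset\{\Im z<0\}$, and let $H$, $C_p$ be as in Lemma \ref{GEO}. For
$p\in O\cap H$ let $k(p)$ be the index on $C_p$ of the zero-free function
$$
\Pi(p,a):=\prod_{j=1}^{m-1}\big(z(q_j)-z(p)\big).
$$
A continuous logarithm on $C_p$ extends to the nearby sets $C_{p'}$. So $k$ is
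locally constant.

Let $p\in O\cap H\cap\partial D$, and let $\lambda\neq0$ be a linear form with
$\Re\lambda(\cdot-p)\geq0$ on $\overline D$. The function $\lambda(1,a)$ has
no zeros on $\overline\Delta_p$, so it has index $0$. The numbers
$\lambda(q_j-p)$ are non-zero and lie in the closed right half-plane. So their
product $\lambda(1,a)^{m-1}\Pi$ has a continuous logarithm, and $k(p)=0$. The
set $(D\cap H)\setminus Y$ is connected, by the dimension bound above.
Therefore
$$
k\equiv0\quad\text{on } O\cap H.
$$

Now let $p\to p_0$. The tangent lines through $p$ tend to $\ell_0=\{z=0\}$,
and $0\in\Delta_p$. We have $\Pi=a^{1-m}\Pi'$, where
$\Pi':=\prod_j(w(q_j)-w(p))$. Thus
\begin{equation}\label{ind}
\text{the index of $\Pi'$ on $C_p$ equals } m-1 .
\end{equation}
If $p_0\notin Y$, then $\Pi'$ tends uniformly to a non-zero constant. So
$m=1$, and (E1) holds.

It remains to treat the case $\partial G\subset Y$. Choose $p_0$ so that
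$\ell_0\in\Sigma^*$ and $d\rho(p_0)\neq0$. From now on use $w$ as the
coordinate on lines near $\ell_0$. Take $p=(i\delta,0)$ with
$\delta\searrow0$; then $p\notin Y$. A tangent line $\ell$ through $p$ has the
form $z=i\delta+cw$, where $c=1/a\to0$. Let $(z',w')$ be its point of contact;
note that $w'\neq0$. Then $\Re z'=\Re(cw')=o(|w'|)$. Since
$(z',w')\in\partial G$, it follows that $z'=o(|w'|)$. Hence
$$
c=-\frac{\rho_w}{\rho_z}(z',w')=\Lambda(w')+o(|w'|),
$$
where the real linear map $\Lambda$ is invertible because $\ell_0$ is regular.

By Remark \ref{CL}(h), $S_\ell(w')=\overline{w'}$. By Remark \ref{CL}(b),
$S_\ell\to S_0$ uniformly near $0$. So
$$
S_\ell(0)=\overline{w'}-S_0'(0)w'+o(|w'|).
$$
The quadratic part of $\rho_{\ell_0}$ has the form
$c_1ws+c_2w^2+\bar c_2s^2$ with $|c_1|>2|c_2|$, and it is zero for
$s=S_0'(0)w$. Hence $|S_0'(0)|\neq1$. Thus $S_\ell(0)=\Lambda'(1/a)+o(1/|a|)$
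with an invertible real linear map $\Lambda'$. So $S_\ell(0)$ has index $\pm1$
on $C_p$.

The product of all roots of $\rho_\ell(0,\cdot)$ is
$\overline{\Pi'}S_\ell(0)$. Up to sign, it equals $\rho(p,\bar p)$ divided by
the coefficient of $s^m$. This coefficient has a non-zero limit, because
$\rho_{\ell_0}$ is irreducible and all roots of $\rho_{\ell_0}(0,\cdot)$ are
finite. So $\overline{\Pi'}S_\ell(0)$ has index $0$, and $\Pi'$ has index
$\pm1$. By \eqref{ind}, $m=2$, and (E2) holds.

This settles the case $n=2$. We have shown that either (E1) holds, or the
irreducible equation of $\partial D$ has bidegree $(2,2)$ and vanishes on
$\partial G$.

(7) {\it The case $n\geq3$.}

Every active line $\ell$ lies in a plane $E$ such that $f$ does not extend
holomorphically to $D\cap E$. The case $n=2$ applies to $(G\cap E,D\cap E)$.
So a non-zero polynomial of bidegree at most $(2,2)$ vanishes on
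$\Gamma_{\ell'}$ for generic lines $\ell'\subset E$ near $\ell$, and by a
passage to the limit the same holds for $\ell$. By (1), $\partial D$ has an
irreducible real equation $\rho$ of bidegree $(m,m)$ with $m\leq2$.

If $m=1$, then (E1) holds. Let $m=2$. By (1), the closed set of lines
$\ell\in\Omega$ for which $D_\ell$ is a disc has no interior points. Take an
active line outside this set. Then $D\cap E$ is not an affine image of the
ball. So the irreducible equation of $E\cap\partial D$ vanishes on
$E\cap\partial G$. It divides $\rho|_E$, and therefore $\rho$ vanishes on
$\ell\cap\partial G$. Such lines are dense in $\Omega$. Hence $\rho$ vanishes
on $\partial G$, and (E2) holds. \qed

\end{document}
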